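\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.0in]{geometry}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{rem}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\CL}{\operatorname{CL}}
\newcommand{\SB}{\operatorname{SB}}
\newcommand{\lm}{\lambda_{\max}}

\begin{document}

\title{Closed orbits of degenerate magnetic fields and gyroscopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the closed orbits of low energy for an arbitrary nonzero magnetic field on a closed Riemannian manifold of any dimension. The field may be degenerate, change rank, and vanish. If $U$ is the set where it is nonzero, and its rank on $U$ is at least $2r$, then {\it every low energy level carries at least $\CL(U)+r$ closed orbits}, where $\CL$ is the cup-length. In dimension four and higher, under an explicit open and dense condition, their number tends to infinity as the energy tends to zero. Both facts follow from a Weinstein--Moser theorem for minima along submanifolds that need not be symplectic. In a special case, this shows that a rapidly spinning disk in a closed oriented $d$-manifold of nonvanishing curvature has at least $d$ periodic motions.
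\end{abstract}

\maketitle

\section{Introduction}

A spinning disk that slides along a surface is deflected like a charged particle. Cox and Levi \cite{CL16} identified the magnetic field with the Gaussian curvature, and noted that this makes the disk an instance of Arnold's problem on magnetic geodesics. For slow motion on a surface the count of closed orbits is classical. A field without zeros has at least two of them on the sphere, and at least three on any other closed oriented surface \cite{A86,G87}.

In higher dimensions the field is a closed 2-form, and being nonzero is much weaker than being nondegenerate. Every field in dimension three is degenerate, and so is the field felt by a spinning disk in a round sphere of dimension greater than two. For a general degenerate field, as far as we know, only one closed orbit has been guaranteed on each low energy level \cite{As24,ABM26}.

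\vskip 0.1in
\noindent{\bf Our main result} is that Arnold's count extends to all fields, all metrics and all dimensions. Every sufficiently low energy level carries at least
\begin{equation}\label{eq:main}
	\CL(U)+r
\end{equation}
geometrically distinct closed orbits. Here $U\ne\emptyset$ is the open set where the field is nonzero, and $2r$ is the least rank of the field on $U$. For instance, a field without zeros on the three-torus has at least four closed orbits at each small speed.
\vskip 0.1in

The difficulty is that a slow charge gyrates with several frequencies, which vary from point to point, pass through resonances, and may drop to zero. Critical points of the action are easy to produce, but they could all be iterates of a few orbits. We show that if the number of orbits stays bounded, then only finitely many frequencies affect the topology of the problem. We then count near a common multiple of the corresponding periods, where each orbit appears at most once.

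The theorems are stated in Section~\ref{sec:results} and proved in Sections~\ref{sec:reduction}--\ref{sec:count}. Section~\ref{sec:heuristic} gives the mechanical picture behind the proof.

\begin{rem}
Earlier multiplicity results in higher dimensions concern symplectic fields, or more generally minima along symplectic submanifolds. The case of a point is the theorem of Weinstein \cite{W73} and Moser \cite{M76}. Kerman \cite{K99} obtained bounds of the form \eqref{eq:main}, and Ginzburg and Kerman \cite{GK99} obtained bounds by Betti numbers, under global conditions on the ratios of the frequencies. Without such conditions, one orbit was found by Ginzburg and G\"urel \cite{GG09} and Usher \cite{U09}; see \cite{BBS26} for a recent account. Outside the symplectic case, Assenza \cite{As24} found one orbit for fields without zeros, and Assenza, Benedetti and Macarini \cite{ABM26} found one for every nonzero field.
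\end{rem}

\begin{rem}
Several of our tools are borrowed. The reduction combines Clarke's dual action \cite{C79} with the method of Amann and Zehnder \cite{AZ80}. Counting near a common multiple of periods is the idea of the common index jump of Long and Zhu \cite{LZ02}. Smith theory was applied to the multiplicity of closed orbits in \cite{Sh22,CGG24}; we need a reverse inequality, Lemma~\ref{lem:smith}.
\end{rem}

\begin{rem}
We treat low energies only. We do not settle the existence of a closed orbit at every energy below the Ma\~n\'e critical value, nor the existence of infinitely many orbits on a fixed level.
\end{rem}

\section{Results}\label{sec:results}

All data are smooth. We write $\CL(U)$ for the largest number of classes of positive degree in $H^*(U;\mathbb Q)$ with nonzero product, and $\SB(U)$ for the sum of the Betti numbers. Closed orbits are counted as subsets of phase space, so iterates are not counted. An energy level is \emph{nondegenerate} if no Floquet multiplier of the return map of a closed orbit within the level is a root of unity.

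\subsection{Magnetic formulation}
Let $\sigma\not\equiv0$ be a closed 2-form on a closed Riemannian manifold $M$. A charge moves according to $D_t\dot\gamma=B\dot\gamma$, where $\langle B\xi,\xi'\rangle=\sigma(\xi,\xi')$. Let $U=\{\sigma\neq0\}$, and let $2r$ be the least rank of $\sigma$ on $U$.

\begin{theorem}\label{thm:magnetic}
\begin{enumerate}
\item[(a)] Every sufficiently low energy level carries at least $\CL(U)+r$ closed orbits, with periods bounded independently of the energy.
\item[(b)] Let $b\le\SB(U)$ be an integer. Every sufficiently low nondegenerate level carries at least $rb$ closed orbits.
\item[(c)] Suppose that $|\sigma\wedge\sigma|^2$ has no critical point on the set where $|\sigma|$ is maximal. Then the number of closed orbits tends to infinity as the energy tends to zero.
\end{enumerate}
\end{theorem}

For symplectic $\sigma$, part (b) is the bound conjectured in \cite{GK99}.

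The hypothesis of (c) is open. It is also dense among pairs consisting of a metric and a field when $\dim M\geq4$. To see this, first change the metric conformally so that $|\sigma|$ has a unique, nondegenerate maximum at a point $x$. Then add a small exact form so that $B_x$ has two simple positive frequencies. Their differentials at $x$ can now be varied independently through the 1-jet of the metric, so we can arrange that $d|\sigma|^2=0$ and $d|\sigma\wedge\sigma|^2\ne0$ at $x$.

\subsection{Hamiltonian formulation}
Let $E\geq0$ be a function on a symplectic manifold $W$. Suppose that $M=E^{-1}(0)$ is a closed submanifold and that the Hessian of $E$ is positive definite on its normal bundle. We assume nothing about the rank of the symplectic form on $M$.

At $x\in M$ the nonzero eigenvalues of the linearized Hamiltonian vector field are $\pm i\lambda_j(x)$, with $\lambda_1(x)\geq\lambda_2(x)\geq\dots>0$. We call the $\lambda_j(x)$ the \emph{frequencies}. Let $U\subset M$ be the open set where there is at least one frequency. Equivalently, $U$ is the set where $M$ is not coisotropic. Let $r$ be the least number of frequencies, with multiplicity, at a point of $U$. The functions
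\[
	F_1=\sum_j\lambda_j^2,\qquad F_2=\sum_j\lambda_j^4
\]
are smooth on $M$.

\begin{theorem}\label{thm:general}
If $U\neq\emptyset$, then statements (a) and (b) of Theorem~\ref{thm:magnetic} hold for the Hamiltonian flow of $E$. The conclusion of (c) holds if $F_2$ has no critical point on the set where $F_1$ is maximal.
\end{theorem}

Theorem~\ref{thm:magnetic} is the case where $W=T^*M$ with the symplectic form twisted by $\sigma$, and $E$ is the kinetic energy. Indeed, the frequencies are then those of $B$, and
\[
	F_1=|\sigma|^2,\qquad F_1^2-F_2=\tfrac12|\sigma\wedge\sigma|^2 .
\]

\subsection{An application to the spinning disk}
Consider a particle of unit mass in a Riemannian manifold $X$, carrying a spin $L\neq0$ in an oriented plane with orthonormal basis $e_1,e_2$. Its equations of motion are
\begin{equation}\label{eq:disk}
	D_t\dot\gamma=L\,R(e_2,e_1)\dot\gamma,\qquad D_t(e_1\wedge e_2)=0,
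\end{equation}
where $R$ is the curvature tensor. On a surface $R(e_2,e_1)$ is the Gaussian curvature times rotation by $\pi/2$, and \eqref{eq:disk} is the equation of the small disk in \cite{CL16}.

\begin{cor}
Let $X$ be closed and oriented, of dimension $d\geq2$, with nowhere vanishing sectional curvature. If $|\dot\gamma|/|L|$ is prescribed and sufficiently small, then \eqref{eq:disk} has at least $d$ closed orbits.
\end{cor}

\begin{proof}
Let $M$ be the bundle of oriented 2-planes of $X$. The system \eqref{eq:disk} is Hamiltonian on the pullback of $T^*X$ to $M$, with $E=\frac12|\dot\gamma|^2$ \cite{St77}. The frequencies are those of $L\,R(e_2,e_1)\neq0$, so $U=M$. The fiber of $M$ is a complex quadric of dimension $d-2$, on which the Euler class $e$ of the tautological plane bundle satisfies $e^{d-2}\neq0$. Multiplying by the fundamental class of $X$ gives $\CL(M)\geq d-1$. Now apply Theorem~\ref{thm:general} and rescale time.
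\end{proof}

\section{The closed orbits: reduction to finite dimensions}\label{sec:reduction}

We use \v Cech cohomology, with rational coefficients unless stated otherwise, and write $H_c$ for compact supports. Thus $H^*(X,X')=H^*_c(X\setminus X')$ for a compact pair. The cohomology of a decreasing intersection of compact sets is the direct limit of their cohomologies; we refer to this as continuity.

If the circle acts on $Z$ with finite stabilizers, we put $h(Z)=H_c^*(Z/S^1)$ and denote the Euler class by $u$. By the Gysin sequence, $h(Z)/u\,h(Z)$ embeds in $H_c^*(Z)$, and $h(Z)=0$ if and only if $H_c^*(Z)=0$.

\subsection{The limit function}
By the Morse--Bott lemma, a neighborhood of $M$ can be identified with a neighborhood of the zero section in a Euclidean bundle $\nu$, so that $E=\frac12|y|^2$ for $y\in\nu$. Let $P\colon T_xW\to\nu_x$ be the projection along $T_xM$, and let $\Pi$ be the Poisson tensor, so that $X_E=\Pi\,dE$. The linearized field is $\Pi P^*P$. It has the same nonzero eigenvalues as the skew-symmetric operator $P\Pi P^*$. Hence the frequencies are the positive eigenvalues of the Hermitian operator
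\[
	A=-iP\Pi P^*\quad\text{on}\quad V=\nu\otimes\mathbb C .
\]
Let $n$ be the largest number of frequencies at a point. Padding with zeros gives a continuous map $\lambda=(\lambda_1,\dots,\lambda_n)$ on $M$. We set
\[
	\lm=\max_M\lambda_1,\qquad \Lambda=\sum_j\lambda_j,\qquad n_\theta=\#\{j:\lambda_j\geq\theta\}\quad(\theta>0),\qquad C_0=4n+\dim M .
\]
Each $n_\theta$ is upper semicontinuous.

For $\theta,\kk\in(0,\infty)^l$ we define, in the sphere bundle $(V^l\setminus0)/\mathbb R_+$,
\[
	Y(\theta)=\Big\{\sum_j\langle(A-\theta_j)z_j,z_j\rangle\geq0\Big\},\qquad
	a_\kk(z)=\frac{\sum_jk_j|z_j|^2}{\sum_j\langle Az_j,z_j\rangle}.
\]
The function $a_\kk$ is considered only where its denominator is positive. The sets $Y(\theta)$ are compact, lie over $U$, and shrink as the entries of $\theta$ grow. Moreover $\{a_\kk\le s\}=Y(\kk/s)$. We call
\[
	Z_\kk(s,s')=\{s<a_\kk\le s'\}
\]
a \emph{window}. For integer $\kk$ the circle acts by $z_j\mapsto e^{ik_jt}z_j$.

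We omit the subscript when $\kk=(1,2,\dots,m)$. The number $m$ is always taken larger than $\lm$ times all the levels under discussion. Its value is then immaterial, since scaling the additional coordinates to zero is an equivariant deformation retraction of the sublevel sets.

\begin{lemma}\label{lem:reduction}
Fix $\bar s>0$. For small $\eps>0$ there is a smooth $S^1$-invariant function $\Psi_\eps$ near $\{a\le\bar s\}$ which tends to $a$ in $C^2$ as $\eps\to0$. Its critical points are mapped injectively and equivariantly to $2\pi$-periodic solutions of
\[
	\dot\gamma=TX_E(\gamma),\qquad E(\gamma)=\eps^2/2 .
\]
Here $T=\Psi_\eps+O(\eps)$, and $\gamma$ stays within $O(\eps)$ of the base point of the critical point. If the level $E=\eps^2/2$ is nondegenerate, then so are the critical circles of $\Psi_\eps$.
\end{lemma}

\begin{proof}
A bar will denote the mean over $\mathbb R/2\pi\ZZ$. Let $S(\gamma)$ be the symplectic area of a small loop divided by $2\pi$. With the appropriate sign convention, the small solutions are the critical points of
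\[
	\mathcal R(\gamma,T)=\eps^{-2}\big(S(\gamma)-T\,\overline{E(\gamma)}\big)+T/2 .
\]

Fix a metric on $W$. By the inverse function theorem, each loop that is $H^1$-close to a point of $M$ is uniquely of the form $\gamma=\exp_q(\eps\zeta)$. Here $q\in M$, and $\zeta$ is a loop in $T_qW$ with $\bar\zeta\perp T_qM$. Transport the normal coordinate of $\gamma(t)$ isometrically to $\nu_q$ along the short geodesic, and call the result $\eps\,y(t)$. Then $E(\gamma)=\frac12\eps^2|y|^2$. For an auxiliary $L^2$ loop $\eta$ in $\nu_q$, put
\[
	\mathcal A_\eps(q,\zeta,\eta,T)=\eps^{-2}S(\gamma)-\overline{\langle\eta,y\rangle}+\frac{\overline{|\eta|^2}}{2T}+\frac T2 .
\]
Its only critical point in $\eta$ is $\eta=Ty$, where it equals $\mathcal R$. The functional $\mathcal A_\eps$ extends smoothly to $\eps=0$, and so does its $L^2$-gradient in $(\zeta,\eta)\in H^1\times L^2$. At $\eps=0$ we have $y=P\zeta$, and the first term becomes the quadratic area functional of $T_qW$.

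At $\eps=0$ the Fourier modes decouple. The constant modes contribute the nondegenerate form $-\langle\bar\eta,P\bar\zeta\rangle+|\bar\eta|^2/2T$. In the nonconstant modes of $\zeta$ there is a unique, nondegenerate critical point, given by $\dot\zeta=\Pi P^*(\eta-\bar\eta)$. It satisfies $(P\zeta)_k=A\eta_k/k$. Eliminating these variables leaves
\[
	\sum_{k\geq1}\Big(\frac{|\eta_k|^2}{T}-\frac{\langle A\eta_k,\eta_k\rangle}{k}\Big)+\frac T2 .
\]
For $T\le\bar s$ the part with $k>m$ is uniformly positive definite. For $k\le m$ write $\eta_k=\rho\sqrt k\,z_k$, with $\rho>0$ and $\sum k|z_k|^2=1$. What remains is
\[
	\rho^2\Big(\frac1T-\frac1{a(z)}\Big)+\frac T2 .
\]
This has a nondegenerate critical point at $T=a(z)$, $\rho=a(z)/\sqrt2$, with value $a(z)/2$.

Thus, for fixed $(q,z)$, we have a critical point of $\mathcal A_0$ in all the other variables, and its Hessian is invertible. The implicit function theorem continues it to small $\eps$. By uniqueness the continuation commutes with time shifts. Let $\Psi_\eps$ be twice the critical value.

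A critical point of $\Psi_\eps$ is then critical for $\mathcal A_\eps$, hence for $\mathcal R$. The loop $\gamma$ determines $q$, $T$ and $\eta$, which gives injectivity. Finally, eliminating nondegenerate variables does not change the nullity. The kernel of the Hessian of $\mathcal R$ consists of the time shift together with the fixed vectors of the linearized return map.
\end{proof}

\subsection{The standing assumption}
For the rest of the proof we assume that there are an integer $N$, a sequence $\eps\to0$ and numbers $T^*_\eps\to\infty$ such that
\begin{equation}\label{eq:assume}
	\text{the level $E=\eps^2/2$ has at most $N$ closed orbits near $M$ of period at most $T^*_\eps$.}
\end{equation}
Theorem~\ref{thm:general} amounts to three consequences of \eqref{eq:assume}:
\begin{itemize}
\item $N\geq\CL(U)+r$;
\item $N\geq r\SB(U)$ if the levels in the sequence are nondegenerate;
\item $F_2$ has a critical point at some maximum of $F_1$.
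\end{itemize}

From now on $\eps$ belongs to this sequence. After passing to a subsequence, the orbits in \eqref{eq:assume} can be numbered so that the $i$th minimal period tends to $2\pi T_i\in[0,\infty]$, and a chosen point of the $i$th orbit tends to $x_i\in M$. A critical circle of $\Psi_\eps$ is a $k$-fold iterate of one of these orbits. Since $k$ is the order of its stabilizer, $k\le m$. Also $1/\lm\le a\le\bar s$. So for small $\eps$ only orbits with $0<T_i<\infty$ occur, and we discard the others. Put
\[
	\PP=\bigcup_i\{T_i,2T_i,3T_i,\dots\},\qquad \Omega=\{1/t:t\in\PP\}.
\]
The set $\PP$ is discrete, and $\Omega\cup\{0\}$ is compact.

If $s<s'$ are regular values of $a$, then for small $\eps$ the pair of sublevel sets of $a$ is equivariantly isotopic to that of $\Psi_\eps$. We will use this without further comment.

We also use the standard theory of isolated critical circles \cite{GM69,Ch93}. The relative cohomology across a critical level is the direct sum of the local cohomologies of the circles on it. The local cohomology lies in degrees between the index and the index plus the nullity.

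\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[(i)] If $[s,s']\cap\PP=\emptyset$, then $H_c^*(Z(s,s'))=0$ over every field.
\item[(ii)] Suppose a critical circle of $\Psi_\eps$ is the $k$-fold iterate of the $i$th orbit, and let $s=kT_i$. For small $\eps$ its local cohomology, over any field or for the functor $h$, lies in degrees within $C_0$ of $2s\Lambda(x_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For small $\eps$ the function $\Psi_\eps$ has no critical value near $[s,s']$. This proves the claim when $s$ and $s'$ are regular. The general case follows by Sard's theorem and continuity.

(ii) Any limit of such circles is critical for $a$, has value $s$, and lies over $x_i$. There the Hessian of $a$ along the fiber is a positive multiple of the form
\begin{equation}\label{eq:hessian}
	\sum_k\big(k|z_k|^2-s\langle A_{x_i}z_k,z_k\rangle\big).
\end{equation}
Both its index and its index plus nullity lie in $[2s\Lambda(x_i)-2n,\,2s\Lambda(x_i)]$. The base adds at most $\dim M$ directions, and definite subspaces of the Hessian persist for small $\eps$.
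\end{proof}

\section{The topology of the limit function}\label{sec:limit}

The aim of this section is Lemma~\ref{lem:key}: the cohomology of $Y(\theta)$ can change only when an entry of $\theta$ crosses $\Omega$. We begin with the part of a window that lies over a set where the counting functions are constant.

\begin{lemma}\label{lem:thom}
Let $\theta'\le\theta$ entrywise, and let the circle act on the summands of $V^l$ with positive weights. Let $D\subset M$ be locally closed, with all $n_{\theta_j}$ and $n_{\theta'_j}$ constant on $D$. Put $d=\sum n_{\theta_j}$ and $d'=\sum n_{\theta_j'}$. Then
\[
	h\big((Y(\theta')\setminus Y(\theta))|_D\big)=\bigoplus_{0\le i<d'-d}H_c^{*-2d-2i}(D)\,u^i ,
\]
compatibly with multiplication by classes from the base.
\end{lemma}

\begin{proof}
Let $G$ be the sum over $j$ of the eigenspaces of $A$, in the $j$th summand, with eigenvalues at least $\theta_j$. Define $G'$ in the same way from $\theta'$. Then $G\subset G'$ are continuous bundles over $D$, of ranks $d$ and $d'$. Scaling the other components to zero retracts $Y(\theta)|_D$ and $Y(\theta')|_D$ fiberwise onto the sphere bundles $S(G)$ and $S(G')$. The difference $S(G')\setminus S(G)$ is the pullback of $G$ to $S(G'/G)$. The claim follows from the Thom isomorphism and the Leray--Hirsch theorem for the weighted projective bundle $S(G'/G)/S^1$.
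\end{proof}

The function $a$ has more symmetry than $\Psi_\eps$, since each Fourier mode can be rotated separately. This gives lower bounds for the cohomology of a window. By a \emph{block} we mean a vector of distinct positive integers.

\begin{lemma}\label{lem:blocks}
Let $\kk^1,\dots,\kk^J$ be blocks with no entries in common. Then
\[
	\sum_{j=1}^J\dim h(Z_{\kk^j}(s,s'))\le\dim h(Z(s,s')).
\]
If $s'-s<1/\lm$, then also $\dim h(Z(s,s'))\le n(\dim M+1)\dim H_c^*(Z(s,s'))$.
\end{lemma}

\begin{proof}
Let a second circle act with weight $jk$ on the mode $k$ when $k$ is an entry of $\kk^j$, and trivially on the other modes. The sets $Z_{\kk^j}(s,s')/S^1$ are disjoint, open and closed parts of its fixed set in $Z(s,s')/S^1$. The first claim is therefore Borel's inequality \cite{B60}: for a circle action on a locally compact finite-dimensional space with finitely many orbit types, $\dim H_c^*$ of the fixed set is at most $\dim H_c^*$ of the space.

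For the second claim, apply Lemma~\ref{lem:thom} to a single point. There $d'-d\le n$, so $u^n$ annihilates the cohomology of each fiber. By the Leray spectral sequence, $u^{n(\dim M+1)}$ annihilates $h(Z(s,s'))$. Now use the Gysin sequence.
\end{proof}

The assumption \eqref{eq:assume} gives an upper bound, at least for certain windows.

\begin{lemma}\label{lem:smith}
For every sufficiently large $s$ there are $\delta\in(0,1/(2\lm))$, a constant $C$, and infinitely many primes $p$ such that
\[
	\PP\cap[ps-\delta,ps+\delta]\subset\{ps\}\qquad\text{and}\qquad \dim H_c^*(Z(ps-\delta,ps+\delta))\le C .
\]
\end{lemma}

\begin{proof}
Take $s$ so large that distinct numbers among the $2s\Lambda(x_i)$ differ by more than $2C_0+3$. Choose $\delta<1/(2\lm)$ so that $2\delta$ is less than each $T_i$, and less than each nonzero distance from $s$ to $T_i\ZZ$. We may assume that $s\pm\delta$ and all the $ps\pm\delta$ are regular values of $a$.

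S\'ark\"ozy's theorem \cite{Sa78} says that a set of integers of positive upper density contains two elements that differ by $p-1$ for some prime $p$. By the pigeonhole principle, it provides arbitrarily large primes for which all the numbers $(p-1)s/T_i$ and $(p-1)s\lambda_j(x_i)$ are as close to integers as we wish. Fix such an odd prime $p$, and then a small $\eps$.

\emph{The critical circles.} If $s\notin T_i\ZZ$, then $T_i\ZZ$ misses $[ps-\delta,ps+\delta]$. If $s\in T_i\ZZ$, then $T_i\ZZ$ meets this interval only at $ps$. So every critical circle of $\Psi_\eps$ in the window is an iterate of order divisible by $p$, and is fixed by $\ZZ_p\subset S^1$.

The fixed set of $\ZZ_p$ consists of the modes divisible by $p$. The limiting Hessian normal to it is the form \eqref{eq:hessian} at the level $ps$, restricted to $p\nmid k$. The number $ps\lambda_j(x_i)$ is a multiple of $p$ if $s\lambda_j(x_i)$ is an integer, and is not an integer otherwise. So the normal Hessian is nondegenerate. Its index is $2\iota$, where
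\[
	\iota=\sum_j\big(\lfloor ps\lambda_j(x_i)\rfloor-\lfloor s\lambda_j(x_i)\rfloor\big)
\]
is the integer nearest to $(p-1)s\Lambda(x_i)$. On the other hand, the proof of Lemma~\ref{lem:basic}(ii) shows that the local cohomology of the circle \emph{within the fixed set} lies in degrees within $C_0$ of $2s\Lambda(x_i)$. By the choice of $s$, these degrees determine $\Lambda(x_i)$, and hence $\iota$.

\emph{Two complexes.} We now use coefficients in $\FF_p$. Let $g$ generate $\ZZ_p$. The standard periodic resolution computes the $\ZZ_p$-equivariant cohomology of a pair by a complex of free $\FF_p[\tau]$-modules, with $\deg\tau=2$. This complex consists of two copies of the cochains, shifted by $0$ and $1$ and tensored with $\FF_p[\tau]$. The copies are joined by the maps $g-1$ and $\tau(1+g+\dots+g^{p-1})$. For a trivial action both maps vanish. Setting $\tau=0$ gives the cone of $g-1$. Since $g$ is homotopic to the identity, the cohomology of this cone has twice the dimension of the ordinary cohomology.

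Filter this complex for the window of $\Psi_\eps$, and for its fixed set, by critical levels. By the equivariant splitting lemma, the local pair of a critical circle is the product of its local pair in the fixed set with a disk modulo its boundary. The disk has dimension $2\iota$, and $\ZZ_p$ acts freely on the boundary. Hence the local equivariant cohomology is free over $\FF_p[\tau]$, and restriction maps it isomorphically onto $\tau^\iota$ times that of the fixed pair.

Each filtration quotient is thus homotopy equivalent to its cohomology. By the homological perturbation lemma we may replace the two complexes by finite free filtered complexes of the same rank, generated by the local cohomologies. Call their differentials $D'$ (window) and $D$ (fixed set). The entries of $D$ are constants. Restriction becomes a filtered map $\varrho$ with $\varrho D'=D\varrho$.

\emph{Comparison of ranks.} Choose a homogeneous basis $(e_b)$ of the fixed complex, compatible with the filtration, in which $D$ maps one set $\mathcal I$ of basis vectors bijectively onto a disjoint set $\mathcal J$ and kills the rest. The degree of $e_b$ determines a number $\iota(b)$ as above. By the choice of $s$, vectors matched by $D$ have the same $\iota$, because their degrees differ by one.

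In a suitable basis of the other complex, $\varrho$ is triangular with diagonal entries $\tau^{\iota(b)}$. Over $\FF_p[\tau^{\pm1}]$ we have $D'=\varrho^{-1}D\varrho$. Since $D$ is supported on $\mathcal J\times\mathcal I$, the corresponding minor of $D'$ is
\[
	\det\big((\varrho^{-1})_{\mathcal{JJ}}\,D_{\mathcal{JI}}\,\varrho_{\mathcal{II}}\big)
	=\pm\,\tau^{\sum_{\mathcal I}\iota-\sum_{\mathcal J}\iota}=\pm1 .
\]
So the rank of $D'$ at $\tau=0$ is at least the rank of $D$. Consequently the ordinary $\FF_p$-cohomology of the window has dimension at most that of its fixed set.

For the function $a$, renumbering the modes identifies the fixed set with $Z(s-\delta/p,s+\delta/p)$. By Lemma~\ref{lem:basic}(i) it has the same cohomology as $Z(s-\delta,s+\delta)$. This comes from a fixed pair of compact manifolds with boundary, so its dimension is bounded over all fields. Finally, rational Betti numbers do not exceed those over $\FF_p$.
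\end{proof}

We now compare the two bounds.

\begin{lemma}\label{lem:key}
Let $\theta'\le\theta$, and suppose that no interval $[\theta_j',\theta_j]$ meets $\Omega$. Then the restriction $H^*(Y(\theta'))\to H^*(Y(\theta))$ is an isomorphism.
\end{lemma}

\begin{proof}
Both points lie in one component $O$ of $((0,\infty)\setminus\Omega)^l$, which is an open box. Let $\kk$ be a block. By Lemmas~\ref{lem:basic}(i) and~\ref{lem:blocks}, the cohomology of $\{a_\kk\le s\}$ can change only at points of $\PP$. Call $s$ \emph{essential} for $\kk$ if small windows around $s$ have nonzero cohomology. By continuity, restriction between two sublevel sets is an isomorphism when there is no essential value between them.

\emph{Step 1. No block $\kk_0$ has an essential value $s_0$ with $\kk_0/s_0\in O$.} Suppose otherwise. Take a small window $Z$ of $a_{\kk_0}$ around $s_0$ and a nonzero class $e\in H_c^*(Z)$. For real $\kk\in(0,\infty)^l$ put
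\[
	c(\kk)=\inf\big\{s: e\text{ is nonzero on }Z\cap\{a_\kk\le s\}\big\}.
\]
Then $c(\kk_0)=s_0$. The function $c$ is monotone and homogeneous of degree one, hence locally Lipschitz.

Let $\kk$ lie in a narrow open cone around $\kk_0$. Then its entries are distinct, and $\kk/c(\kk)\in O$. Moreover, small windows of $a_\kk$ around $c(\kk)$ are contained in $Z$. They have nonzero cohomology, because $e$ vanishes below them and not above them. So for integer $\kk$ in the cone, $c(\kk)$ is essential, and in particular $c(\kk)\in\PP$.

By Rademacher's theorem, $c$ is differentiable at some point $\kk^*$ of the cone, which we normalize by $c(\kk^*)=1$. Its gradient $I$ there has nonnegative entries, and $I\cdot\kk^*=1$. By homogeneity,
\begin{equation}\label{eq:linear}
	c(\kk)=I\cdot\kk+o(1)\quad\text{as $\kk\to\infty$ within bounded distance of the ray }\mathbb R_+\kk^* .
\end{equation}

We claim that the group $I\cdot\ZZ^l$ is discrete. If not, choose $\ee\in\ZZ^l$ with $0<I\cdot\ee<\min T_i/(N+1)$. For a large integer vector $\kk$ near the ray, the numbers $c(\kk+j\ee)$ with $0\le j\le N$ are $N+1$ distinct points of $\PP$ in an interval shorter than every $T_i$. This is impossible, as $\PP$ is a union of at most $N$ progressions.

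So $I\cdot\ZZ^l=t\ZZ$ with $t>0$. For each large integer $\kappa$, round $\kappa t\kk^*$ to an integer vector and add a bounded correction, to get $\kk(\kappa)$ with $I\cdot\kk(\kappa)=\kappa t$. By \eqref{eq:linear}, the distance from $\kappa t$ to $\PP$ tends to zero. Letting $\kappa\to\infty$ so that all the $(\kappa-1)t/T_i$ approach integers, we find that $t\in\PP$.

Suppose $I$ has a single nonzero entry $I_j$. Then $I_j=t$, so $k_j^*=1/t\in\Omega$. This contradicts $\kk^*\in O$.

Suppose instead that $I$ has at least two nonzero entries. Since $I/t$ is an integer vector, there is $\ee\in\ZZ^l$ with $I\cdot\ee=0$ and with no zero entry. Apply Lemma~\ref{lem:smith} to a large multiple $s=\kappa t$. Given $J$, consider the vectors
\[
	\kk^j=\kk(p\kappa)+j\ee,\qquad 1\le j\le J .
\]
For large $p$ they are blocks in the cone, with no entries in common. By \eqref{eq:linear}, each $c(\kk^j)$ lies within $\delta$ of $ps$, and so equals $ps$. Thus each $Z_{\kk^j}(ps-\delta,ps+\delta)$ has nonzero cohomology. Lemmas~\ref{lem:blocks} and~\ref{lem:smith} now give $J\le n(\dim M+1)C$. Since $J$ was arbitrary, this is a contradiction.

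\emph{Step 2.} Call a ray \emph{good} if it contains a block. Good rays are dense. By Step 1, restriction between two points of $O$ on the same good ray is an isomorphism.

By subdividing the segment we may assume that $\theta'$ and $\theta$ are close. Then some good ray contains nearby points $\alpha<\theta'\le\theta<\beta$, where $<$ means strict inequality in every entry. The map $H^*(Y(\alpha))\to H^*(Y(\theta))$ is injective, since it becomes so after further restriction to $Y(\beta)$.

It is also surjective. By continuity, any class on $Y(\theta)$ extends to $Y(\alpha')$ for some $\alpha'<\theta$ close to $\theta$ on a good ray. Along that ray it extends to $Y(\alpha'')$ with $\alpha''<\alpha$ in $O$, and hence to $Y(\alpha)$.

The same reasoning applies with $\theta'$ in place of $\theta$, and the lemma follows.
\end{proof}

\section{The closed orbits: the count}\label{sec:count}

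\subsection{Significant spectra}
Let $\Delta=\{\mu_1\geq\dots\geq\mu_n\geq0\}$ be the space of spectra. We regard $n_\theta$ and $\Lambda$ also as functions on $\Delta$. Let $\Delta_\Omega$ be the countable compact set of spectra with all entries in $\Omega\cup\{0\}$.

A finite set $\Theta\subset(0,\infty)\setminus\Omega$ of thresholds divides $\Delta$ into \emph{cells}, namely the level sets of $(n_\theta)_{\theta\in\Theta}$. Each cell meets $\Delta_\Omega$ in an open and closed subset of $\Delta_\Omega$. The cohomology of a cell $Q$ is by definition $H_c^*(\lambda^{-1}Q)$, and $Q$ is \emph{acyclic} if this vanishes.

We will often use the following observation. If a combination of the $n_\theta$ with positive coefficients is constant on a set, then by semicontinuity each of these $n_\theta$ is locally constant there. So the closed sets $\{\sum_{\theta\in\Theta}n_\theta\geq d\}$ filter $M$, and each step is a topological disjoint union of preimages of cells. In particular, suppose a cell is subdivided by further thresholds, and all the pieces except possibly one are acyclic. Then the cell has the cohomology of that piece.

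\begin{lemma}\label{lem:acyclic}
A cell disjoint from $\Delta_\Omega$ is acyclic.
\end{lemma}

\begin{proof}
Let $Q$ be such a cell. We may add a threshold above $\lm$, so assume that $\Theta=\{\theta_1,\dots,\theta_q\}$ contains one, and that $\lambda^{-1}Q\neq\emptyset$. Then there are consecutive thresholds $\alpha<\beta$ such that $[\alpha,\beta]$ misses $\Omega$ and $n_\alpha>n_\beta$ on $Q$.

For a large integer $L$, form the vector that consists of $\beta$ followed by $L^i$ copies of $\theta_i$ for each $i$. Form a second vector by replacing the first entry with $\alpha$. By Lemma~\ref{lem:key}, the difference of the two sets $Y$ has zero cohomology.

Filter this difference by the cells of $\Theta$, and let the circle act with all weights equal to one. By Lemma~\ref{lem:thom}, a cell contributes only in degrees within $C_0$ of $2\sum_iL^in_{\theta_i}$. For large $L$ these ranges are far apart for different cells, so all the connecting maps vanish. Hence every contribution is zero. The contribution of $Q$ contains a copy of $H_c^*(\lambda^{-1}Q)$.
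\end{proof}

Call $\mu\in\Delta_\Omega$ \emph{significant} if every cell containing $\mu$ contains a cell that is not acyclic. The set $\cS$ of significant spectra is compact. It is contained in $\lambda(M)$, since the cells around a point can be made arbitrarily small.

\begin{lemma}\label{lem:cells}
A cell disjoint from $\cS$ is acyclic. If $\mu\neq0$ is isolated in $\cS$, then all the cells that miss $0$ and meet $\cS$ exactly in $\mu$ have the same cohomology $G_\mu$, as a module over $H^*(U)$. Moreover $G_\mu\neq0$.
\end{lemma}

\begin{proof}
Let $Q\cap\cS=\emptyset$. Cover the compact set $Q\cap\Delta_\Omega$ by finitely many cells that contain only acyclic cells, and subdivide $Q$ by all their thresholds. Each piece either lies in one of these cells or misses $\Delta_\Omega$. So all the pieces are acyclic, and hence so is $Q$.

It follows that two cells as in the second statement both have the cohomology of their intersection. Such a cell contains a cell that is not acyclic, and that cell must contain $\mu$. Hence $G_\mu\neq0$.
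\end{proof}

Let $\cT=\Lambda(\cS)$, a countable compact set, and let $\cS_v=\{\mu\in\cS:\Lambda(\mu)=v\}$. Each $\cS_v$ is finite. Indeed, $\Omega\cup\{0\}$ has no infinite strictly increasing sequence. So an infinite subset of $\Delta_\Omega$ contains two distinct spectra that are comparable entrywise, and these have different sums.

If $v>0$ is isolated in $\cT$, the points of $\cS_v$ are therefore isolated in $\cS$, and we put
\[
	G_v=\bigoplus_{\mu\in\cS_v}G_\mu .
\]
The \emph{length} of an $H^*(U)$-module is the least $\ell$ such that all products of $\ell$ classes of positive degree annihilate it. Length is subadditive in exact sequences, and $H^*(U)$ has length $\CL(U)+1$. Let $\ell_v\geq1$ be the length of $G_v$.

\subsection{A window near a common period}

\begin{lemma}\label{lem:count}
Let $\cT'$ be a finite set of positive isolated points of $\cT$. Then
\[
	N\geq\sum_{v\in\cT'}(\ell_v+r-1).
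\]
If the levels in \eqref{eq:assume} are nondegenerate, then $N\geq r\sum_{v\in\cT'}\dim G_v$.
\end{lemma}

\begin{proof}
Fix $\delta>0$ smaller than $1/(4\lm)$ and than every $T_i/2$. Consider the finitely many positive entries $\mu_j$ of the spectra $\mu\in\cS_v$, $v\in\cT'$. There are arbitrarily large $s$ such that the distance from each $s\mu_j$ to $\ZZ$ is less than both $\delta\mu_j$ and $1/(2n)$. These conditions are open. So we may also assume that $s_\pm=s\pm\delta$ are regular values of $a$, and that no number $k/s_\pm$ lies in $\Omega$. We use the thresholds $k/s_\pm$ with $k\le m$, and put
\[
	Z=Z(s_-,s_+),\qquad d_\pm=\sum_kn_{k/s_\pm}=\sum_j\lfloor s_\pm\lambda_j\rfloor .
\]

For $\mu\in\cS_v$ the number $d_+(\mu)$ is the integer $d_v$ nearest to $sv$. The difference $d_+(\mu)-d_-(\mu)$ is the number $r_\mu$ of positive entries of $\mu$. Since $\mu\in\lambda(U)$, we have $r_\mu\geq r$.

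\emph{The cohomology of the window.} By Lemmas~\ref{lem:thom} and~\ref{lem:cells}, a cell contributes to $h(Z)$ only if it contains some $\mu'\in\cS$. It then contributes in degrees within $C_0$ of $2s\Lambda(\mu')$. Call the degrees within $C_0$ of $2sv$ the \emph{band} of $v$.

Let $v\in\cT'$. Since $v$ is isolated in $\cT$, for large $s$ the parts of $Z$ over $\{d_+>d_v\}$ and over $\{d_+<d_v\}$ have no cohomology in the band of $v$ or next to it. So in this band $h(Z)$ agrees with $h(Z|_{D_v})$, where $D_v=\{d_+=d_v\}\subset M$. The identification respects multiplication by $H^*(U)$ and by $u$.

The set $D_v$ is a topological disjoint union of preimages of cells for the thresholds $k/s_+$. For large $s$, the significant spectra in these cells are exactly the points of $\cS_v$, and no two lie in the same cell. Hence
\begin{equation}\label{eq:Dv}
	H_c^*(D_v)=G_v .
\end{equation}
Subdividing by the thresholds $k/s_-$ and applying Lemma~\ref{lem:thom}, we obtain, up to shifts of degree,
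\begin{equation}\label{eq:band}
	h(Z|_{D_v})=\bigoplus_{\mu\in\cS_v}\ \bigoplus_{0\le i<r_\mu}G_\mu\,u^i .
\end{equation}
Starting from a suitable element, we can therefore multiply successively by $\ell_v-1$ classes of positive degree from $H^*(U)$, and then $r-1$ times by $u$, without reaching zero. This gives a chain of $\ell_v+r-1$ nonzero classes of $h(Z)$, all in the band of $v$.

\emph{The critical circles.} Fix a small $\eps$. Let $X_0\subset\dots\subset X_q$ be regular sublevel sets of $\Psi_\eps$, from the level $s_-$ to the level $s_+$, with one critical value between consecutive levels. For a nonzero homogeneous class $e\in h(X_q\setminus X_0)=h(Z)$, let $j(e)$ be the least $j$ such that $e$ is nonzero on $X_j\setminus X_0$.

For $j=j(e)$ this restriction comes from $h(X_j\setminus X_{j-1})$. So some critical circle on that level has local cohomology in the degree of $e$. A class $\beta$ of positive degree vanishes near the finitely many critical points in the quotient, and hence annihilates $h(X_j\setminus X_{j-1})$. Thus $j(\beta e)>j(e)$ whenever $\beta e\neq0$.

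Our chain therefore gives $\ell_v+r-1$ critical circles with local cohomology in the band of $v$. By Lemma~\ref{lem:basic}(ii), for large $s$ no circle has local cohomology in two bands. Since $2\delta<T_i$, no two circles in the window are iterates of the same orbit. This proves the first inequality.

A nondegenerate circle contributes at most one to $\dim h(Z)$. So the second inequality follows from \eqref{eq:band}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}}
By Lemma~\ref{lem:count}, the set $\cT$ has at most $N$ positive isolated points. Isolated points are dense in a countable compact set. Hence $\cT$ is finite, and so is $\cS$.

Apply Lemma~\ref{lem:count} with $\cT'=\cT\setminus\{0\}$, and keep the notation of its proof. The compact set
\[
	M_s=\{d_+\geq1\}=\{\lambda_1\geq1/s_+\}
\]
is filtered by the closed sets $\{d_+\geq d\}$. By Lemma~\ref{lem:cells} and \eqref{eq:Dv}, the nonzero cohomologies of the steps are the $G_v$ with $v\in\cT'$. So $H^*(M_s)$ has length at most $\sum\ell_v$ and dimension at most $\sum\dim G_v$.

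The sets $M_s$ exhaust $U$ as $s\to\infty$. Hence any finite-dimensional subspace of $H^*(U)$ restricts injectively to $M_s$ for large $s$. It follows that
\[
	\sum_{v\in\cT'}\ell_v\geq\CL(U)+1,\qquad \sum_{v\in\cT'}\dim G_v\geq\SB(U).
\]
In particular $\cT'$ is not empty. Lemma~\ref{lem:count} now gives $N\geq\CL(U)+r$, and $N\geq r\SB(U)$ in the nondegenerate case.

It remains to find a maximum of $F_1$ that is critical for $F_2$. Fix $\kappa\geq0$. The function $F_1+\kappa F_2=\sum_j(\lambda_j^2+\kappa\lambda_j^4)$ is a uniform limit of functions $\sum_{\theta\in\Theta}g_\theta n_\theta$ with all $g_\theta>0$. The set where such a function is maximal on $M$ is compact, and is a topological disjoint union of preimages of cells. One of these cells therefore has $H_c^0\neq0$, and so meets $\cS$. Passing to the limit, we see that $F_1+\kappa F_2$ attains its maximum over $M$ at a spectrum in $\cS$.

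Since $\cS$ is finite, a single $\mu\in\cS$ serves for a sequence $\kappa\downarrow0$. Any $x\in M$ with $\lambda(x)=\mu$ is then a maximum of $F_1$, and is critical for $F_1+\kappa F_2$ for all these $\kappa$. Hence $dF_2(x)=0$. This completes the proof of Theorem~\ref{thm:general}, and with it that of Theorem~\ref{thm:magnetic}. \qed

\section{A heuristic explanation of the finiteness of $\cS$}\label{sec:heuristic}

This section is not part of the proof. A slow charge performs several gyrations at once, with actions $I_j$, while its center moves under the effective energy $\sum_jI_j\lambda_j(x)$. An orbit of bounded period needs two things: the center must sit at a critical point of this energy, and the excited frequencies must be commensurable.

If the critical point moves as the $I_j$ are varied, then the ratios of the frequencies typically move with it. They pass through infinitely many rational values, and each of these should give a new closed orbit once the energy is small enough. This is part (c) of Theorem~\ref{thm:magnetic}. In Lemma~\ref{lem:key} the gradient $I$ plays the role of the vector of actions, and the blocks are the resonances.

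So if the number of orbits stays bounded, the critical points required by topology must keep the same frequencies as the actions vary. These are the significant spectra. Near each of them the system resembles a family of harmonic oscillators with constant frequencies, whose common period gives the window of Lemma~\ref{lem:count}. In \eqref{eq:main}, the position of the center accounts for $\CL(U)+1$ orbits and the choice of oscillation for $r-1$ more.

\begin{thebibliography}{99}

\bibitem{AZ80} H. Amann and E. Zehnder, Nontrivial solutions for a class of nonresonance problems and applications to nonlinear differential equations, \emph{Ann. Scuola Norm. Sup. Pisa} 7 (1980), 539--603.

\bibitem{A86} V. I. Arnold, First steps in symplectic topology, \emph{Russian Math. Surveys} 41 (1986), 1--21.

\bibitem{As24} V. Assenza, Magnetic curvature and existence of a closed magnetic geodesic on low energy levels, \emph{Int. Math. Res. Not.} (2024).

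\bibitem{ABM26} V. Assenza, G. Benedetti and L. Macarini, Periodic magnetic geodesics with every low energy: existence and localization, arXiv:2609.21931.

\bibitem{BBS26} G. Benedetti, J. Bimmermann and S. Sanjay, On the rigidity of Hamiltonians which are Zoll near a minimum, with an application to magnetic systems and almost-K\"ahler manifolds, arXiv:2604.06951.

\bibitem{B60} A. Borel, \emph{Seminar on Transformation Groups}, Princeton University Press, 1960.

\bibitem{Ch93} K.-C. Chang, \emph{Infinite Dimensional Morse Theory and Multiple Solution Problems}, Birkh\"auser, 1993.

\bibitem{CGG24} E. \c Cineli, V. L. Ginzburg and B. Z. G\"urel, Closed orbits of dynamically convex Reeb flows: towards the HZ- and multiplicity conjectures, preprint, 2024.

\bibitem{C79} F. H. Clarke, A classical variational principle for periodic Hamiltonian trajectories, \emph{Proc. Amer. Math. Soc.} 76 (1979), 186--188.

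\bibitem{CL16} G. Cox and M. Levi, Gaussian curvature and gyroscopes, arXiv:1607.03217.

\bibitem{G87} V. L. Ginzburg, New generalizations of Poincar\'e's geometric theorem, \emph{Funct. Anal. Appl.} 21 (1987), 100--106.

\bibitem{GG09} V. L. Ginzburg and B. Z. G\"urel, Periodic orbits of twisted geodesic flows and the Weinstein--Moser theorem, \emph{Comment. Math. Helv.} 84 (2009), 865--907.

\bibitem{GK99} V. L. Ginzburg and E. Kerman, Periodic orbits in magnetic fields in dimensions greater than two, arXiv:math/9902148.

\bibitem{GM69} D. Gromoll and W. Meyer, On differentiable functions with isolated critical points, \emph{Topology} 8 (1969), 361--369.

\bibitem{K99} E. Kerman, Periodic orbits of Hamiltonian flows near symplectic critical submanifolds, \emph{Int. Math. Res. Not.} (1999), no. 17, 953--969.

\bibitem{LZ02} Y. Long and C. Zhu, Closed characteristics on compact convex hypersurfaces in $\mathbb R^{2n}$, \emph{Ann. of Math.} 155 (2002), 317--368.

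\bibitem{M76} J. Moser, Periodic orbits near an equilibrium and a theorem by Alan Weinstein, \emph{Comm. Pure Appl. Math.} 29 (1976), 727--747.

\bibitem{Sa78} A. S\'ark\"ozy, On difference sets of sequences of integers III, \emph{Acta Math. Acad. Sci. Hungar.} 31 (1978), 355--386.

\bibitem{Sh22} E. Shelukhin, On the Hofer--Zehnder conjecture, \emph{Ann. of Math.} 195 (2022), 775--839.

\bibitem{St77} S. Sternberg, Minimal coupling and the symplectic mechanics of a classical particle in the presence of a Yang--Mills field, \emph{Proc. Nat. Acad. Sci. USA} 74 (1977), 5253--5254.

\bibitem{U09} M. Usher, Floer homology in disk bundles and symplectically twisted geodesic flows, \emph{J. Mod. Dyn.} 3 (2009), 61--101.

\bibitem{W73} A. Weinstein, Normal modes for nonlinear Hamiltonian systems, \emph{Invent. Math.} 20 (1973), 47--57.

\end{thebibliography}

\end{document}
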